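\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\bc}{\mathbf{c}}
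\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\IBL}{\mathrm{IBL}_\infty}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\Tel}{\mathrm{Tel}}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\fr}{\mathrm{fr}}

\begin{document}

\title[$\IBL$ structures in Floer theory]{$\IBL$ structures in Floer theory:\\ a Hamiltonian symplectic field theory in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve a master equation on moduli spaces of Riemann surfaces of all genera decorated with Floer data. By counting Floer curves over the solution, we associate to every Liouville domain with nondegenerate boundary a Hamiltonian of the form predicted by symplectic field theory, that is, an action filtered $\IBL$ structure on the good Reeb orbits. It is canonical up to filtered isomorphism, and Viterbo's transfer map extends to a morphism of these structures. Only classical transversality is used. As an application, the positive $S^1$-equivariant symplectic homology of any Liouville domain is an involutive Lie bialgebra with canonical higher operations. We also specialize the construction to loop spaces.
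\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

This paper deals with the relation between Hamiltonian Floer theory, symplectic field theory (SFT), and string topology. We \emph{define} a Weyl algebra whose coefficients are families of Riemann surfaces with Floer data, and we \emph{solve} the master equation in it. By counting Floer curves over the solution we \emph{construct}, for every Liouville domain, a Hamiltonian of the kind postulated by Eliashberg, Givental and Hofer~\cite{EGH}, in all genera and with any number of inputs and outputs. We \emph{prove} that it is canonical and that exact embeddings induce morphisms, and we \emph{apply} this to cotangent bundles. The analysis involved is the classical transversality, compactness and gluing theory of Floer's equation.

Coefficients are complex numbers, and gradings are modulo $2$ unless stated otherwise.

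For a contact manifold with an exact filling $W$, SFT predicts a homotopy involutive Lie bialgebra, or $\IBL$ algebra, generated by the good Reeb orbits~\cite{EGH,CL,CFL}. Its linear part corresponds to positive $S^1$-equivariant symplectic homology $SH^{S^1,+}_*(W)$~\cite{BO}, which is defined without virtual techniques. One would like to have the whole structure on the Floer side. Latschev and Oancea~\cite{LO} obtained its first homological layer. For strongly essential Weinstein domains of dimension at least $8$, they derived a Lie bialgebra on reduced equivariant symplectic homology from the product $\mu$, the coproduct $\lambda$ and the BV operator. They left involutivity aside, and they suggested that a chain level theory in all genera should lead to $\IBL$ structures in the same way. Even the genus zero part of such a Floer theoretic SFT is recorded as an expectation in~\cite[Remark~3.9]{Siegel} and~\cite[\S7.8]{HS}.

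Our main result provides the structure in all genera.

\medskip
{\bf Theorem~A.} {\it (Theorem~\ref{thm:main}) Let $W$ be a Liouville domain of dimension $2n$ with nondegenerate contact boundary. To each good closed Reeb orbit $\gamma$ associate a variable $q_\gamma$ of parity $\CZ(\gamma)+n-3$, and put $p_\gamma=\hbar\,\p/\p q_\gamma$. Counts of Floer curves determine an odd series
$$
\HH_W=\sum_{g\ge0}\ \sum_{\Gamma^+,\Gamma^-\neq\varnothing} n_g(\Gamma^+,\Gamma^-)\,\hbar^{g-1}q^{\Gamma^-}p^{\Gamma^+}
\qquad\text{with}\qquad \HH_W\circ\HH_W=0,
$$
in which the total period of $\Gamma^-$ never exceeds that of $\Gamma^+$. Moreover:

(i) The linear part of $\HH_W$ computes $SH^{S^1,+}_*(W)$ with its action filtration.

(ii) Up to filtered $\IBL$ isomorphism, $\HH_W$ is independent of all choices.

(iii) The cubic terms of genus zero induce the bracket $\sE\mu(\sM\otimes\sM)$ and the cobracket $(\sE\otimes\sE)\lambda\sM$, where $\sE$ and $\sM$ are the erase and mark maps.

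(iv) If the canonical bundle is trivialized, then $\HH_W$ has degree $-1$ for the SFT grading $|q_\gamma|=\CZ(\gamma)+n-3$, $|\hbar|=2n-6$.}

\medskip
The next statement is the counterpart of the SFT potential of an exact cobordism.

\medskip
{\bf Theorem~B.} {\it (Theorem~\ref{thm:transfer}) For an exact codimension zero embedding $U\hookrightarrow\operatorname{int}W$ of such domains, Viterbo's transfer map is induced by a filtered $\IBL$ morphism from $\HH_W$ to $\HH_U$.}

\medskip
Forgetting the filtration, we obtain invariants of the completion.

\medskip
{\bf Theorem~C.} {\it (i) (Corollary~\ref{cor:invariance}) For every Liouville domain, $SH^{S^1,+}_*(W)$ is an involutive Lie bialgebra. This is the first layer of an $\IBL$ structure whose isomorphism class is invariant under Liouville isomorphisms.

(ii) (Theorem~\ref{thm:string}) For every closed oriented manifold $Q$, the equivariant loop homology $H^{S^1}_*(\Lambda Q,Q)$ carries an $\IBL$ structure, canonical up to isomorphism. If $Q$ is spin, an exact Lagrangian embedding $Q\subset\operatorname{int}W$ induces an $\IBL$ morphism $SH^{S^1,+}_*(W)\to H^{S^1}_*(\Lambda Q,Q)$.}

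\medskip
The construction starts from the following observation. Regard all ends of a surface as outputs, an input being an output of negative slope. Floer data obeying the maximum principle then exist precisely when the slopes satisfy $b_1+\dots+b_k\ge0$. The wall $\sum b_i=0$ contains the simplices of output weights used in~\cite{EO,LO}, for all divisions of the ends into inputs and outputs at once. We do not compactify the resulting parameter spaces by hand. In~\S\ref{sec:moduli} we set up nonequivariant Floer operations at chain level in all genera. In~\S\ref{sec:master} we assemble them into a Weyl algebra in which the surfaces of type $(g,k)$ contribute the homology of the moduli space $M_{g,k}$, multiplied by the class dual to the wall. Harer's vanishing theorem then shows that the master equation has an essentially unique solution.

In~\S\ref{sec:SH} we represent this Weyl algebra on a Fock space, using that the circle acts trivially on constant orbits. Because we use a discrete set of slopes, the operations respect the action only up to a small error. The algebra needed to remove this error is prepared in~\S\ref{sec:algebra}. Theorems~B and~C are proved in~\S\S\ref{sec:transfer}--\ref{sec:string}.

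We do not compare $\HH_W$ with a Hamiltonian defined by virtual counts of punctured holomorphic curves, we do not prove a composition law for the morphisms of Theorem~B, and we do not compute higher coefficients in examples.

\medskip
{\bf Relation to other work.} The chain level structures previously constructed on symplectic chains, as far as we know, have genus zero and a single output or a single input. They include $L_\infty$ structures~\cite{Fabert,BES}, the framed $E_2$ structure of Abouzaid, Groman and Varolgunes~\cite{AGV}, and the differential graded algebra of Ekholm and Oancea~\cite{EO}. The homotopy theory of the expected operations in higher genus is studied in~\cite{Deshmukh}. With virtual techniques, contact homology is constructed in~\cite{Pardon,BH} and a version of rational SFT in~\cite{MZ}. All genera are addressed in Ishikawa's preprint~\cite{Ishikawa} and in the polyfold program~\cite{FishHofer}; the recent paper~\cite{Zhou} still takes full SFT as a hypothesis. Algebraic models for equivariant string topology are given in~\cite{NW,CV}.

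Several of our tools are borrowed. Weighted outputs appear in Sullivan's work~\cite{Sullivan}. Solving a master equation by a vanishing theorem on moduli spaces is Costello's approach~\cite{Costello} to the string vertices of Sen and Zwiebach~\cite{SenZwiebach}. Working with all regular families of Floer data at once follows~\cite{AGV}, and our model for them is the Boardman--Vogt construction~\cite{BV}. Telescopes come from~\cite{AS}, and they are used with both signs of the slope in~\cite{GGV}. The use of finite truncations is modelled on~\cite{FOOO}.

\section{Filtered $\IBL$ algebras}\label{sec:algebra}

\subsection{Main definitions}
Let $V,V'$ be graded vector spaces. We consider collections
$$
\fp=(\fp_{k,l,g}:\Sym^kV\to\Sym^lV'),\qquad k,g\ge0,\quad l\ge1,
$$
in which either the \emph{complexity} $\chi=2g-2+k+l$ is positive, or $(k,l,g)=(1,1,0)$. The component $\fp_{1,1,0}$ is the \emph{linear part}. We identify $\fp$ with the series $\sum\hbar^{k+g-1}z^\chi\fp_{k,l,g}$. The formal variable $z$ only ensures convergence and will be suppressed. Let $*$ be the convolution product of maps $\Sym V\to\Sym V'$, and let $e^\fp$ be the convolution exponential.

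For $V=V'$, the operator $\wh\fp=\fp*\mathrm{id}$ is, in a basis $(q_\gamma)$, a sum of normally ordered monomials $\hbar^{g-1}q^{\Gamma^-}p^{\Gamma^+}$ with $|\Gamma^+|=k$ and $|\Gamma^-|=l$. These operators form a Lie algebra $\fw(V)$ under the commutator.

\begin{definition}
An \emph{$\IBL$ structure} on $V$ is an odd element $\HH\in\fw(V)$ with $\wh\HH^2=0$. A \emph{morphism} from $\HH$ to $\HH'$ is an even collection $\ff$ with $e^\ff\wh\HH=\wh\HH'e^\ff$. In both cases the components with $k=0$ are required to vanish. If we drop this requirement, we speak of \emph{curved} structures and morphisms.
\end{definition}

Up to a degree shift, this is the definition in~\cite[\S\S2,7]{CFL}. Commutators, compositions and the morphism equation are sums over connected directed graphs without oriented cycles, and complexity is additive over the vertices. In particular, a morphism with invertible linear part is invertible. If $\xi\in\fw(V)$ is even and of positive complexity, then $\exp\wh\xi$ is the exponential of a morphism from $\HH$ to $e^{\operatorname{ad}\xi}\HH$, called a \emph{gauge transformation}. The same formulas apply in the curved case. For an uncurved structure, $\HH_{2,1,0}$ and $\HH_{1,2,0}$ induce an involutive Lie bialgebra structure on the homology of the linear part.

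\begin{lemma}\label{lem:split}
Let $C=V\oplus Z$ be a direct sum of complexes with $Z$ contractible. Any curved structure on $C$ with this linear part is gauge equivalent to one of the form $\p_Z+\HH$ with $\HH\in\fw(V)$. The inclusion and the projection are then morphisms. If the given structure is uncurved, so are $\HH$ and the gauge transformation.
\end{lemma}

\begin{proof}
As a complex, $\fw(C)=\fw(V)\oplus\mathfrak z$, where $\mathfrak z$ consists of the terms with some input or output in $Z$. A contraction of $Z$ induces one of $\mathfrak z$ which preserves $(k,l,g)$. Suppose the terms of positive complexity less than $\chi$ lie in the subalgebra $\fw(V)$. By the master equation, the $\mathfrak z$-component in complexity $\chi$ is closed. The contraction provides a gauge transformation which removes it.
\end{proof}

An \emph{action complex} is a complex $(V,\p)$ with a basis $q_\gamma$ and \emph{actions} $T_\gamma>0$, finitely many below any bound, such that $\p$ strictly lowers the action. Its \emph{persistent homology} is the system of spaces $H(V^{\le a})$. A collection is \emph{filtered} if it never raises the total action. This excludes components with $k=0$.

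The \emph{$N$-truncation} of a filtered collection consists of the finitely many coefficients with complexity at most $N$ and total input action at most $N$. The equations for these coefficients involve no others, so we can speak of \emph{$N$-structures} and \emph{$N$-morphisms}. An \emph{equivalence} between filtered structures, or $N$-structures, with linear part $\p$ is a filtered morphism, or $N$-morphism, which induces the identity on persistent homology. By the five lemma its linear part is invertible, so it has a filtered inverse.

\subsection{From approximate to exact filtrations}

\begin{definition}
An \emph{$\eps$-model} of $(V,\p)$ consists of an unbounded sequence $0<b_1<b_2<\cdots$ which avoids the actions and satisfies $b_1\le\eps$ and $b_{j+1}-b_j\le\eps$; a complex $C=\bigoplus_{j\ge1}C_j$ in which each $C_{\le j}$ is a subcomplex; and compatible isomorphisms $H(C_{\le j})\cong H(V^{\le b_{j+1}})$. The \emph{level} of $C_j$ is $\ell_j=(b_j+b_{j+1})/2$.

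A collection between $\eps$-models is \emph{almost filtered} if its linear part raises the level by at most $\eps$, and its terms of complexity $\chi\ge1$ raise the total level by at most $4\eps\chi$.
\end{definition}

\begin{lemma}\label{lem:round}
Fix $N$ and action complexes $V,V'$, and let $\eps$ be small enough. An almost filtered curved structure on an $\eps$-model of $V$ determines an $N$-structure on $V$, up to equivalence. An almost filtered curved morphism between such structures on models of $V$ and $V'$ gives an $N$-morphism inducing the same map on persistent homology up to action $N$. For this it suffices to have the morphism in complexity at most $N$ and on inputs of total level at most $N+1$.
\end{lemma}

\begin{proof}
By the normal form of filtered complexes over a field, $C=V_\eps\oplus Z$, where $Z$ has a filtered contraction and the differential of $V_\eps$ strictly lowers the level. A complex with the latter property is determined by its persistent homology, and isomorphisms of persistent homology lift to filtered isomorphisms. So for small $\eps$ we can identify $V_\eps$ with $V$ up to action $N+1$, compatibly with the given isomorphisms. Levels and actions then differ by at most $\eps/2$.

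Apply Lemma~\ref{lem:split}. As the bound $4\eps\chi$ is additive, the resulting structure on $V_\eps$ and the morphisms $V_\eps\rightleftarrows C$ are almost filtered. In complexity at most $N$, this structure and any composite $V_\eps\to C\to C'\to V'_\eps$ therefore raise the total action by at most a constant times $\eps$, where the constant depends only on $N$. The finite sums of actions of $V$ and $V'$ form a closed discrete set. Hence for small $\eps$ the action is not raised at all on inputs of action at most $N$, and we can truncate. Uniqueness follows by taking the identity of $C$ as the morphism.
\end{proof}

\begin{lemma}\label{lem:limit}
(i) Let $\HH_N$, $N\ge1$, be $N$-structures on $(V,\p)$ such that $\HH_{N+1}$ truncates to a structure equivalent to $\HH_N$. There is a filtered structure whose truncations are equivalent to the $\HH_N$, and it is unique up to equivalence.

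(ii) Let two filtered structures and a map of persistent homology be given. If the map is induced by an $N$-morphism for each $N$, then it is induced by a filtered morphism.
\end{lemma}

\begin{proof}
A system of polynomial equations in countably many complex unknowns is solvable if all its finite subsystems are. Indeed, the equations generate a proper ideal. The residue field of a maximal ideal containing it has countable dimension over $\C$, hence equals $\C$.

For (ii), take as unknowns the coefficients of the morphism. The condition on homology is a system of linear equations. For existence in (i), take as unknowns the coefficients of $\HH$ and, for each $N$, those of an equivalence from $\HH_N$ to the truncation of $\HH$. A finite subsystem is solved by $\HH_{N_0}$ for large $N_0$. Uniqueness follows from (ii).
\end{proof}

\section{Moduli spaces of Floer surfaces}\label{sec:moduli}

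\subsection{Colors and surfaces}
Let $(W,\theta)$ be a Liouville domain with completion $\wh W$ and radial coordinate $r$. A \emph{color} is a pair $c=(H_t,J_t)$ of a nondegenerate Hamiltonian and a compatible almost complex structure which is regular for it. Outside a compact set, $J_t$ is of contact type and $H_t=br+\mathrm{const}$, where the \emph{slope} $b$ is nonzero and $|b|$ is not a Reeb period. The Floer complex $FC(c)$ is finite dimensional. An orbit $x$ has parity $\CZ(x)-n$, and the differential lowers the action $\int x^*\theta-\int H$. The \emph{dual color} is $\bar c=(-H_{-t},J_{-t})$. Reversal of orbits gives an even, graded symmetric, perfect pairing of $FC(c)$ with $FC(\bar c)$.

A \emph{Floer surface} of type $(g;\bc)$, where $\bc=(c_1,\dots,c_k)$ and $k\ge1$, consists of the following.
\begin{itemize}
\item A compact connected Riemann surface of genus $g$ with $k$ analytically parametrized boundary circles. Either $2g-2+k>0$, or the surface is a straight annulus whose boundary parametrizations are rotations of the standard ones.
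\item A $1$-form $K$ with values in Hamiltonians, and a domain dependent compatible $J$. Near the $i$th boundary circle they are given by $c_i$, in the coordinates of a negative half-cylinder attached there. Outside a compact subset of $\wh W$, the structure $J$ is of contact type and $K=r\alpha+\alpha'$ for real $1$-forms $\alpha,\alpha'$ with $d\alpha\le0$.
\end{itemize}
After attaching the half-cylinders we have Floer's equation $(du-X_K)^{0,1}=0$. All ends are outputs, and an output of color $\bar c$ is the same as an input of color $c$. Boundary circles of dual colors can be sewn.

Let $\cD(g;\bc)$ be the space of Floer surfaces, and $C_*$ its unnormalized smooth singular chains. In families, the boundary neighborhoods and compact sets above are locally uniform. By Stokes' theorem, $\cD(g;\bc)$ is empty if $\sum b_i<0$. Otherwise the choices of $K$ form a nonempty convex set. The choices of $J$, and of boundary parametrizations inducing given asymptotic markers, are contractible. Hence
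\begin{equation}\label{eq:homology}
H_*(\cD(g;\bc))=\begin{cases}H_*(M^\fr_{g,k})&\text{if }\sum b_i\ge0,\\ 0&\text{if }\sum b_i<0.\end{cases}
\end{equation}
Here $M^\fr_{g,k}$ is the moduli space of punctured surfaces with asymptotic markers. In particular $M^\fr_{0,2}=S^1$, and exchanging the two punctures acts trivially on it. We write $M_{g,k}$ for the coarse moduli space without markers.

\subsection{Cells and their counts}
A \emph{cell} of type $(g;\bc)$ is a connected graph with $k$ numbered legs and the following decorations. Each half-edge has a color, which is $c_i$ on the $i$th leg, and the two halves of an edge have dual colors. Each vertex $v$ carries a smooth simplex $\Delta^{d_v}\to\cD_v$ of Floer surfaces whose boundary circles are indexed by the half-edges at $v$. Each edge is labelled \emph{free} or \emph{broken}. The total genus is $g$.

A cell is a family of surfaces over $\prod_v\Delta^{d_v}\times[0,\infty]^{\text{free edges}}$, where the last coordinates are the lengths of necks inserted at the free edges. Broken edges have infinite length. Oriented cells, up to isomorphism, span a complex. Its boundary consists of the faces of the simplices and of two faces for each free edge. At length $\infty$ the edge becomes broken. At length $0$ it is contracted, the surfaces are sewn, and the product of simplices is subdivided by the Eilenberg--Zilber shuffle map. Since this map is associative and commutative, $\p^2=0$.

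Take a connected subgraph made of free edges, and regard all other half-edges at its vertices as ends. Set some of its edge lengths to $0$ and let the others range over $(0,\infty)$. Let the remaining parameters range over the relative interior of the convex hull of some set of vertices of its product of simplices. The cell is \emph{regular} if all parametrized Floer problems obtained in this way are transverse.

Regular cells span a subcomplex $\cF(g;\bc)$. \emph{Joining} two legs of dual colors by a broken edge preserves regularity. The two legs may belong to one cell or to two cells, and we require that some leg remains.

\begin{proposition}\label{prop:cells}
(i) Sewing all broken edges, and sending cells with a free edge to zero, defines a quasi-isomorphism $\cF(g;\bc)\to C_*(\cD(g;\bc))$ which turns joining into sewing.

(ii) Counting rigid solutions defines even chain maps
$$
\Phi:\cF(g;\bc)\to FC(c_1)\otimes\dots\otimes FC(c_k)
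$$
which commute with renumbering and turn joining into contraction with the pairing.
\end{proposition}

\begin{proof}
(i) First consider all cells, filtered by the number of edges. On the associated graded complex, each edge contributes the acyclic tensor factor $\text{free}\mapsto\text{broken}$. So the inclusion of $C_*(\cD(g;\bc))$, as the cells without edges, is a quasi-isomorphism. Sewing is a left inverse.

It remains to compare regular cells with all cells. Filter by the number of edges plus the number of free edges. Coinvariants of finite groups are exact, so we may fix a labelled graph. We must show that $\bigotimes_vC_*(\cD_v)$ is acyclic modulo regular tuples of simplices.

Let $x$ be a chain with regular boundary. For each $v$, the simplices occurring in $x$ at $v$ and their faces form a finite $\Delta$-complex. Deform the family over this complex by a homotopy which adds a small compactly supported term to $K$. Choose the homotopies for different vertices independently. Their prism operators give a chain homotopy $P$ from the identity to a chain map $f$.

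Consider one of the problems in the definition of regularity for a term of $f(x)$ or $P(\p x)$. If all homotopy parameters vanish on its polytope, it is one of the problems attached to $\p x$, and it is transverse. Otherwise some vertex is being perturbed over the whole open polytope. By unique continuation, a nonzero element of the cokernel vanishes on no open subset of the connected domain. So the variations of $K$ on that vertex make the universal linearized operator surjective, and generic homotopies give transversality. Then $x=f(x)-P(\p x)-\p P(x)$ is a boundary modulo regular chains.

(ii) Solutions stay in a compact set by the maximum principle~\cite[Lemma~7.2]{AS}. The curvature is bounded above and vanishes on the necks and ends, so the energy is bounded. There is no bubbling, by exactness. By regularity, zero-dimensional moduli spaces are finite and avoid the proper faces of the shuffle subdivision. The ends of one-dimensional moduli spaces correspond to a single face of the cell or to a single Floer trajectory at a leg. The usual gluing theorem for one neck shows that $\Phi$ is a chain map. For a cell with broken edges, the count is by definition the contraction of the counts of its pieces.

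We use the usual coherent orientations~\cite{FH,Abouzaid}, obtained by capping off all ends and taking the complex orientation on closed surfaces. They are compatible with renumbering and gluing. The index is
\begin{equation}\label{eq:index}
n(2-2g-k)-\textstyle\sum_i\CZ(x_i),
\end{equation}
which shows that $\Phi$ is even.
\end{proof}

\begin{remark}\label{rem:classes}
The proof applies to any class of data with enough small perturbations, and countably many transversality conditions can be imposed at once. We may also impose an open condition on the fully sewn surface.

The perturbations may be required to vanish to infinite order along finitely many contact hypersurfaces on which the data have the form prescribed at infinity, provided the slopes are not periods there. In particular they can be supported in a fixed region $\{r\le r_1\}$. Indeed, suppose a solution maps a boundary collar of slope $b$ into such a hypersurface. Then $\p_su$ is tangent to the contact distribution and $u^*\theta$ is a constant multiple of $dt$. Hence the energy density vanishes, and we obtain a Reeb orbit of period $|b|$, which is excluded.
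\end{remark}

\subsection{Cylinders}
Put $\Cyl(c,c')=\cF(0;\bar c,c')$. For $b\le b'$ its homology is $H_*(S^1)$. Joining makes these complexes into a dg category, to which we adjoin identities. A cylinder can be attached to one leg of a cell, or to two legs at once.

We can therefore compute with formal graded sums of colors as if they were complexes with a pairing between $c$ and $\bar c$. Linear maps and bilinear forms are matrices of cylinders, and $\p$ acts on their entries. The adjoint $x^*$ of a cylinder is obtained by exchanging its legs, and signs follow the Koszul rule. The map $\Phi$ turns each identity into the corresponding one for Floer complexes. Until we apply $\Phi$, we use the $\Z$-grading by the dimension of cells.

Let $u$ have degree $-2$, and extend the pairing so that $u^*=-u$.

\begin{lemma}\label{lem:cyl}
(i) Every color has a \emph{twisting}, that is, a series $\delta=\sum_{j\ge1}u^j\delta_j$ of degree $-1$ in $\Cyl(c,c)[[u]]$ with $\p\delta+\delta^2=0$ and $[\delta_1]=[S^1]$. Then $-\delta^*$ is a twisting of $\bar c$.

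(ii) Between twisted colors with $b\le b'$ there is a \emph{continuation}, that is, a chain map $\kappa=\sum_{j\ge0}u^j\kappa_j$ of degree $0$ for the differentials $\p+\delta$, with $[\kappa_0]=[\mathrm{pt}]$. Any two continuations are homotopic. The homotopy is unique up to boundaries and multiples of $\kappa\circ\p_u\delta$.
\end{lemma}

\begin{proof}
Construct the coefficients inductively. The obstructions to $\delta_j$ for $j\ge2$, to $\kappa_j$, and to the $j$th coefficient of a homotopy lie in $H_{2j-2}(S^1)$, $H_{2j-1}(S^1)$ and $H_{2j}(S^1)$ respectively. The only ones lying in nonzero groups are $[\kappa_0\delta_1-\delta'_1\kappa_0]$ and $[\kappa_0-\kappa'_0]$, and both vanish. The homology of $\Cyl(c,c')[[u]]$ in degree $1$ is detected by the coefficient of $u^0$, so it is spanned by $\kappa\circ\p_u\delta$. Finally, $[\delta_1^*]=[S^1]$ because exchanging the punctures acts trivially on $M^\fr_{0,2}$.
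\end{proof}

The complex $FC^{S^1}(c)=FC(c)((u))/uFC(c)[[u]]$, with differential $\p+\Phi(\delta)$, is the equivariant Floer complex. The usual families of cylinders~\cite{Seidel,BO} are one way to choose $\delta$ and $\kappa$, and by the lemma the choice is immaterial.

\subsection{Small autonomous data}\label{ssec:small}
Fix a path of autonomous almost complex structures, possibly constant, of contact type on $\{r\ge r_0\}$. An \emph{invariant datum} on a cylinder is a $t$-independent datum $(H_s\,dt,J_{\phi(s)})$, where $H_s$ is linear on $\{r\ge r_0\}$ and $\phi(s)$ is the parameter of the path. Its \emph{size} is
$$
\|H\|_{C^2}+\int\|\p_sH_s\|_{C^0}\,ds+\sup|\phi'|,
$$
with norms taken over $\R\times\{r\le r_0\}$. The following is a variant of~\cite[Theorem~7.3]{SZ}.

\begin{lemma}\label{lem:small}
There is $\eta>0$ such that, for invariant data of size less than $\eta$, all finite energy solutions and all elements of the cokernels of their linearizations are independent of $t$.
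\end{lemma}

\begin{proof}
The periodic orbits are constant, solutions stay in $\{r\le r_0\}$, and their energy is $O(\eta)$. By elliptic estimates $\|du\|_\infty\to0$ uniformly as $\eta\to0$. Trivialize by unitary parallel transport, first along $u(s,0)$ and then along short geodesics. The linearized operator becomes $\bar\p+A$, with $\bar\p=\p_s+i\p_t$ and $\|A\|_\infty=o(1)$.

The section $\xi=\p_tu$ lies in its kernel. As it is the derivative of a short closed loop, its average $\bar\xi$ over $t$ satisfies $\|\bar\xi\|_2=o(1)\|\xi\|_2$. By Fourier expansion,
$$
2\pi\|\xi-\bar\xi\|_2\le\|\bar\p\xi\|_2\le\|A\|_\infty\|\xi\|_2 .
$$
So $\xi=0$ for small $\eta$. Then $A$ is independent of $t$, the Fourier modes decouple, and the same estimate for the adjoint excludes nonzero modes in the cokernel.
\end{proof}

In particular, a small Morse--Smale pair is a color. For two such colors, let $\Cyl^\eta(c,c')$ be spanned by the regular cells of annuli with invariant data whose sewn size is less than $\eta$. If the space of such data is nonempty, it is homotopy equivalent to $S^1$: for fixed length and rotation it is convex, and it can be lengthened by constant pieces. By Lemma~\ref{lem:small}, invariant perturbations suffice for transversality. So Remark~\ref{rem:classes} shows that $\Cyl^\eta(c,c')$ has homology $H_*(S^1)$.

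Setting all rotation angles to zero defines an idempotent chain map $\Pi$ on these complexes, compatible with composition and adjoints. It does not change the Floer problem, so $\Phi\Pi=\Phi$. We call a series $\sum u^jx_j$ in $\Cyl^\eta[[u]]$ \emph{elementary} if $\Pi x_j=0$ for $j\ge1$. In that case
\begin{equation}\label{eq:elementary}
\Phi(x_j)=0\qquad\text{for all }j\ge1.
\end{equation}

Lemma~\ref{lem:cyl} holds with elementary series. Indeed, for $j\ge1$ the obstruction cycles lie in the direct summand $\ker\Pi$, and we choose their primitives there. For twistings we always use annuli with the constant datum $c$. Such cells are automatically regular, and composing with them does not change sizes.

\section{The master equation on moduli spaces}\label{sec:master}

\subsection{Ladders}
A \emph{ladder of mesh $\eps$} is a sequence of twisted colors $c_i$, $i\in\Z$, with $c_{1-i}=\bar c_i$, together with continuations $\kappa:c_i\to c_{i+1}$ such that $\kappa^*=\kappa$. The slopes are unbounded and satisfy $0<b_{i+1}-b_i\le\eps$. To achieve $\kappa^*=\kappa$, choose $\kappa$ freely for $i\ge1$, and average the middle map $c_0\to c_1$ with its adjoint.

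Let $\sv,\se$ be symbols of degrees $0,-1$. Put $\sd\sv=\se$, and pair them by $(\sv,\se)=1=-(\se,\sv)$. Then $\sd$ is skew-adjoint. Form the two-sided telescope
$$
R=\bigoplus_{i\in\Z}(\sv c_i\oplus\se c_i),\qquad D=\p+\delta+\sd(1-\kappa)\quad\text{on }R((u)).
$$
We have $D^2=0$, and $D$ is skew-adjoint for the graded skew-symmetric pairing of $R$. Let $\Omega$ be the coefficient of $u$ in the extension of this pairing to $R((u))$. It is graded symmetric, and both $Y=R[u^{-1}]$ and $uR[[u]]$ are isotropic.

For a map on $Y$, we use the subscripts $-$ and $+$ for its components in $Y$ and in $uR[[u]]$. Then $(Y,D_-)$ is the quotient complex $R((u))/uR[[u]]$. Write
$$
Y=\bigoplus_{j\in\Z}Y_j,\qquad Y_j=(\sv c_j\oplus\se c_{j+1})[u^{-1}],
$$
and give $Y_j$ the \emph{level} $\ell_j=(b_j+b_{j+1})/2$. Note that $\ell_{-j}=-\ell_j$. The summand $\sd\cdot1$ of $D$ lowers $j$ by one, and all other summands preserve $j$.

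\begin{lemma}\label{lem:omega}
The form $\omega=\Omega(D\otimes1)$ on $Y$ has degree $2$, is graded skew-symmetric and closed, and pairs $Y_j$ only with $Y_{-j}$.
\end{lemma}

\begin{proof}
Let $\tau$ be the twist map. Then $\omega\tau=\Omega(1\otimes D)=-\omega$. By isotropy, $\omega=\Omega(D_+\otimes1)$. Since $DD_-=-DD_+$, we get
$$
\omega(D_-\otimes1)=-\Omega(DD_+\otimes1)=-\Omega(D_+\otimes D_-)=-\omega(1\otimes D_-).
$$
The last claim holds because $D_+$ preserves $j$ and $\Omega$ pairs $j$ with $-j$.
\end{proof}

A \emph{propagator} is a bilinear form $P$ of degree $2$ on $Y$, with components only on $Y_{-j}\otimes Y_j$ for $j\ge0$, such that $P-P\tau$ is closed. The standard one is $\omega^+$. Here the superscript $+$ means that we keep the components with $j>0$ and half of the component with $j=0$.

For any propagator, the form $\sigma=-dP$ is odd and symmetric. A priori its components have indices $(-j,j)$, $(-j+1,j)$ or $(-j,j+1)$ with $j\ge0$. By symmetry, only $(0,0)$, $(0,1)$ and $(1,0)$ occur.

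\subsection{The Weyl algebra}
Fix a propagator $P$ and $\rho\in\{2\eps,4\eps\}$. For $k\ge1$ and $\chi=2g-2+k>0$, put
$$
\fg_{g,k}=\Big(\prod_{\ell_{j_1}+\dots+\ell_{j_k}\le\rho\chi}\cF(g;Y_{j_1},\dots,Y_{j_k})\Big)_{\fS_k},
\qquad \fg=\prod_{g,k}\fg_{g,k}.
$$
Here $\cF$ is extended multilinearly, and the first product is taken in each degree. The boundary of cells and the differential of $Y$ on each leg give a differential $d$ on $\fg_{g,k}$.

Let $\mathfrak A$ be defined in the same way from finite disjoint unions of cells, with the level condition imposed on each connected component. Let $m$ denote disjoint union. Let $P_{12}$ be the sum over all ways of joining a leg of a first factor to a leg of a second factor by $P$, and let $\Box$ be the sum over all ways of joining an unordered pair of legs by $\sigma$. Terms having a component without legs are set to zero. Define
$$
x\star y=m\,e^{P_{12}}(x\otimes y).
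$$

\begin{lemma}
The triple $(\mathfrak A,\star,d+\Box)$ is a dg algebra, and $\fg$ is a dg Lie subalgebra for the commutator.
\end{lemma}

\begin{proof}
Joining by $P$ preserves the total level, joining by $\sigma$ does not raise it, and $\chi$ is additive. So the level condition is preserved. The legs of $y$ which are joined in $x\star y$ have nonnegative levels. Once the other legs are fixed, the level condition on $y$ bounds these levels, so all sums are finite.

Both triple products equal $m\,e^{P_{12}+P_{13}+P_{23}}$. Since $\sigma$ is odd and closed, $(d+\Box)^2=0$. The Leibniz rule follows from
$$
[d,e^{P_{12}}]=-\sigma_{12}e^{P_{12}}\qquad\text{and}\qquad\Box m=m(\Box_1+\Box_2+\sigma_{12}).
$$
In the commutator of connected elements, the terms without any joining cancel.
\end{proof}

\subsection{Solving the master equation}

\begin{proposition}\label{prop:homology}
There is a canonical isomorphism $H_i(\fg_{g,k},d)\cong H_{i+1}(M_{g,k})_{\fS_k}$.
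\end{proposition}

\begin{proof}
We compute before taking coinvariants. Subdivide $\R$ at the slopes, and give $\R^k$ the product subdivision. Let $\sv c_i$ correspond to the vertex $b_i$, and $\se c_i$ to the edge $[b_{i-1},b_i]$. Our complex is then a product over cubes. The colors of a cube are those of its top vertex, and its indices $j_1,\dots,j_k$ are those of its bottom vertex. We use the finite filtration by the dimension of the cube.

A single cube contributes $\cF(g;\bc)[u_1^{-1},\dots,u_k^{-1}]$, twisted by $\delta$ on each leg. This vanishes if the sum of the slopes is negative. Otherwise, by Proposition~\ref{prop:cells} and~\eqref{eq:homology}, we can replace $\cF(g;\bc)$ by the normalized chains of $M^\fr_{g,k}$, and the cylinders by those of $S^1$. Since $[\delta_1]=[S^1]$, the twisted complex $C_*(S^1)[u^{-1}]$ is a semifree resolution of the trivial $C_*(S^1)$-module. So the cube contributes the equivariant homology of $M^\fr_{g,k}$ for the action of $(S^1)^k$ on the markers. The stabilizers are finite, and this is $H_*(M_{g,k})$. The isomorphism takes the coefficient of $u_1^0\cdots u_k^0$ and forgets the markers. It is therefore $\fS_k$-equivariant, and it turns each $\kappa$ into the identity.

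It follows that the first page of the spectral sequence is the cellular cochain complex
$$
C^*\big(\R^k,A\cup B;\,H_*(M_{g,k})\big).
$$
Here $A$ is the union of the cubes whose top vertex has negative coordinate sum, and $B$ is the union of the cubes of total level greater than $\rho\chi$. Since $k\le3\chi$, the coordinate sum on $B$ exceeds $\rho\chi-k\eps/2>0$. Thus $A$ and $B$ are disjoint. The set $A$ is nonempty and closed under decreasing the coordinates, so any compact subset contracts in $A$ to a common lower bound. Hence $A$ is contractible, and similarly so is $B$. The cohomology of $(\R^k,A\cup B)$ is therefore one-dimensional, in degree $1$, with trivial action of $\fS_k$. We take as its generator the coboundary of a function equal to $0$ on $A$ and to $1$ on $B$.
\end{proof}

\begin{theorem}\label{thm:master}
There is an element $\cS=\sum\cS_{g,k}\in\fg$, with $\cS_{g,k}$ of degree $6g-7+2k$, such that
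$$
(d+\Box)\cS+\tfrac12[\cS,\cS]=0\qquad\text{and}\qquad[\cS_{0,3}]=\tfrac1{3!}[\mathrm{pt}].
$$
Any two such \emph{solutions} are gauge equivalent.
\end{theorem}

\begin{proof}
By Harer's theorem~\cite{Harer}, $H_i(M_{g,k})$ vanishes for $i>4g-4+k$ if $g,k\ge1$, and for $i>k-3$ if $g=0$. Moreover $H_1(M_{1,1})=0$, and $H_1(M_{0,4})$ is the irreducible two-dimensional representation of $\fS_4$. Hence
\begin{equation}\label{eq:vanishing}
H_i(M_{g,k})_{\fS_k}=0\quad\text{for }i\ge6g-7+2k,\quad\text{except for }H_0(M_{0,3}).
\end{equation}

Order the pairs $(g,k)$ first by complexity and then by genus. The component $(g,k)$ of the equation reads $d\cS_{g,k}=O_{g,k}$, where $O_{g,k}$ involves only earlier terms. Since $P$ has degree $2$ and $\sigma$ has degree $1$, the element $O_{g,k}$ has degree $6g-8+2k$. It is closed by the Jacobi identity and the earlier equations. By Proposition~\ref{prop:homology} and~\eqref{eq:vanishing} it is exact. So any choice of $\cS_{0,3}$ extends to a solution.

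If two solutions agree before $(g,k)$, their difference at $(g,k)$ is closed. It is exact by~\eqref{eq:vanishing}, or by the normalization if $(g,k)=(0,3)$. The gauge transformation defined by a primitive removes it and changes no earlier term.
\end{proof}

The existence proof works equally for a propagator with coefficients in the dg algebra $\C[t,dt]$, because extending scalars does not change the homology of $d$.

\section{$\IBL$ structure on equivariant symplectic homology}\label{sec:SH}

Assume that $\p W$ is nondegenerate. We use the following result~\cite{BO,Gutt}: in characteristic zero, the equivariant symplectic homology of a positive action window containing a single period has a basis indexed by the good Reeb orbits of that period, in degrees $\CZ(\gamma)$. Hence there is an action complex $(V_W,\p)$, with a basis indexed by the good orbits, whose persistent homology is filtered $SH^{S^1,+}_*(W)$. We fix it, together with this identification, and grade it by $\CZ+n-3$.

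\begin{theorem}\label{thm:main}
The construction below determines a filtered $\IBL$ structure $\HH_W$ on $(V_W,\p)$, up to equivalence. On homology, up to the signs of the degree shift,
$$
(\HH_W)_{2,1,0}=\sE\mu(\sM\otimes\sM),\qquad(\HH_W)_{1,2,0}=\tfrac12(\sE\otimes\sE)\lambda\sM .
$$
If the canonical bundle is trivialized, then $\HH_W$ has degree $-1$ for $|\hbar|=2n-6$.
\end{theorem}

The maps in these formulas are described in~\S\ref{ssec:cubic}.

\subsection{The Fock representation}
A ladder is \emph{grounded} if $c_1$ is an autonomous Morse--Smale pair, and its twisting and the middle continuation $c_0\to c_1$ are elementary of size less than $\eta/10$. Here $\eta$ is a constant of Lemma~\ref{lem:small} for the constant path at the almost complex structure of $c_1$. Grounded ladders of any mesh exist. We take $\eps$ smaller than all periods.

Let $\Phi(Y)$ be the complex obtained from $Y$ by replacing colors with Floer complexes, and put
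$$
C=\Phi(Y)/\Phi(Y_{\le0})=\bigoplus_{j\ge1}\Phi(Y_j).
$$
There is a quasi-isomorphism
\begin{equation}\label{eq:cone}
C_{\le j}\longrightarrow\operatorname{Cone}\big(FC^{S^1}(c_1)\to FC^{S^1}(c_{j+1})\big).
\end{equation}
It keeps $\sv c_1$, kills the other $\sv c_i$, and sends each $\se c_i$ to $\se c_{j+1}$ by the composite of the maps $\kappa$. The cone computes $SH^{S^1,+}_*(W)$ in action less than $b_{j+1}$. This identification is canonical, because the ambiguity $\kappa\circ\p_u\delta$ in Lemma~\ref{lem:cyl} has zero count on $c_1$. Thus $C$ is an $\eps$-model of $V_W$.

Call a propagator \emph{admissible} if $\Phi(P)$ vanishes on $Y_0\otimes Y_0$. The component of $\omega$ on $Y_0\otimes Y_0$ is made of coefficients of positive powers of $u$ in elementary series. So by~\eqref{eq:elementary} the standard propagator is admissible.

\begin{proposition}\label{prop:fock}
For an admissible propagator, counting defines a morphism of dg Lie algebras $\fg\to\fw(C)$ whose values are almost filtered. Hence a solution $\cS$ gives an almost filtered curved structure on $C$.
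\end{proposition}

\begin{proof}
The form $\Phi(P)$ only has components $(-j,j)$ with $j\ge1$. So its differential only has components $(i,j)$ with $i\le0<j$. This differential is the symmetric form $-\Phi(\sigma)$, and therefore it vanishes. Consequently $\Phi\Box=0$, and $y\mapsto\Phi(P)(y,\cdot)$ is a chain map from $\Phi(Y)$ to the dual of $C$.

Let $y\in\Phi(Y)$ act on $\Sym\,C$ as multiplication by its class in $C$, plus $\hbar$ times the derivation $\Phi(P)(y,\cdot)$. Send $x\in\fg_{g,k}$ to $\hbar^{g-1}$ times the normally ordered operator defined by $\Phi(x)$. This is a chain map. By Wick's formula and Proposition~\ref{prop:cells}(ii), the product $\star$ becomes composition. The powers of $\hbar$ agree, because joining along $s$ pairs of legs gives genus $g_1+g_2+s-1$.

Legs of positive level become outputs, and legs of level $-\ell<0$ become inputs of level $\ell$. So the level condition says that the total level is raised by at most $\rho\chi$. In particular the sums defining each component are finite on given inputs. Finally, every term has an output: if all legs lie in $Y_{<0}$, then all slopes are negative and there is no Floer surface.
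\end{proof}

Given $N$, Lemma~\ref{lem:round} now yields an $N$-structure on $V_W$ from every grounded ladder of sufficiently small mesh, with its standard propagator.

\subsection{Independence of choices}

\begin{proposition}\label{prop:independence}
For $\eps$ small enough in terms of $N$, the equivalence class of this $N$-structure depends neither on the grounded ladder nor on the solution.
\end{proposition}

\begin{proof}
A solution for $\rho=2\eps$ is also one for $\rho=4\eps$. So independence of the solution follows from Theorem~\ref{thm:master}, Proposition~\ref{prop:fock} and Lemma~\ref{lem:round}.

\smallskip
{\it Step~1. Refinement.} Suppose the twisted colors of one grounded ladder, whose data we denote with primes, form a subsequence of those of another. For consecutive colors $c_i,c_{i'}$ of the subsequence, choose a homotopy $\nu$ between $\kappa^{i'-i}$ and $\kappa'$. As for $\kappa$, we can arrange $\nu^*=\nu$. With the appropriate sign of $\nu$, the formulas
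$$
\iota(\se y)=\se y,\qquad\iota(\sv y)=\sum_{0\le a<i'-i}\sv\,\kappa^ay+\se\,\nu y\qquad(y\in c_i)
$$
define a $u$-linear chain map $R'((u))\to R((u))$. It preserves the pairing. Indeed, the terms with $a>0$ pair trivially with the image of $\iota$, and the two terms involving $\nu$ cancel because $\sd\nu$ is skew-adjoint.

Put $\psi=\Omega(\iota_+\otimes\iota_-)$ on $Y'$. Since $\iota$ is an isometry and $Y'$ is isotropic, $\psi=-\Omega(\iota_-\otimes\iota_+)$. So $\psi$ is skew-symmetric. Expanding $\omega'=\Omega(D\iota\otimes\iota)$ gives
\begin{equation}\label{eq:homotopy}
\omega'=\iota_-^*\omega-\psi(D'_-\otimes1+1\otimes D'_-).
\end{equation}
The map $\iota$ sends the summand belonging to an interval of the coarse subdivision into the summands belonging to its subintervals. Hence $\psi$ pairs $Y'_j$ only with $Y'_{-j}$, and $\iota_-^*(\omega^+)$ is a propagator. By~\eqref{eq:homotopy}, with the appropriate sign,
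$$
P_t=(1-t)\,\omega'^+ +t\,\iota_-^*(\omega^+)\pm dt\,\psi^+
$$
is a propagator over $\C[t,dt]$.

Choose a solution $\cS_t$ for $P_t$ with $\rho=2\eps$. Applying $\iota_-$ to every leg is a morphism from the Lie algebra of $(Y',P_1)$ with $\rho=2\eps$ to that of $(Y,\omega^+)$ with $\rho=4\eps$, because it changes the total level by at most $k\eps/2\le2\eps\chi$. It preserves the generator in Proposition~\ref{prop:homology}, since it extends a function on the coarse vertices to a step function on the fine ones. So it maps $\cS_1$ to a solution for the fine ladder.

\smallskip
{\it Step~2. Two admissible refinements.} We use Step~1 in the following cases.
\begin{itemize}
\item[(a)] The two ladders have the same $c_1$ and the same middle continuation, and $\nu=0$ in the middle.
\item[(b)] The coarse ladder omits exactly $c_0$ and $c_1$. The continuation $c_1\to c_2$ and the middle homotopy $\nu$ are elementary.
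\end{itemize}
In case (b), equation~\eqref{eq:elementary} shows that $\Phi(\omega)$ vanishes on $Y_{-1}\oplus Y_0\oplus Y_1$ and that $\Phi(\iota_+)$ vanishes on $Y'_0$. So in both cases $P_t$ is admissible. Proposition~\ref{prop:fock} turns $\cS_t$ into a family $\HH_t+dt\,\xi_t$ on $C'$. Integrating $\xi_t$ gives an almost filtered gauge transformation from $\HH_0$ to $\HH_1$.

In case (a), the map $\Phi(\iota_-):C'\to C$ intertwines all operations of $\HH_1$ with those of the fine ladder. In case (b), the summand $C_1$ is an acyclic subcomplex, and all operations of positive complexity vanish on inputs from it. So the $\eps$-model $C/C_1$ inherits a structure, and both maps
$$
C'\longrightarrow C/C_1\longleftarrow C
$$
intertwine all operations. Under~\eqref{eq:cone} these are the canonical identifications on homology. By Lemma~\ref{lem:round}, the two ladders give equivalent $N$-structures.

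\smallskip
{\it Step~3. Connecting two ladders.} Let a grounded ladder have $c_1=(H,J)$. Insert the color $(\zeta H,J)$ and its dual, with $\zeta>0$ as small as we like. A slow rescaling gives an elementary continuation from $(\zeta H,J)$ to $(H,J)$ of size less than $3\eta/10$. The composite of the three new continuations then has size less than $\eta$. By~\S\ref{ssec:small} it has an elementary homotopy to the old middle continuation. This is a move of type (b).

Given two grounded ladders, we first apply this move until both colors $c_1$ and both middle continuations are very small compared with the constant of Lemma~\ref{lem:small} for a path joining the two almost complex structures. By a second move of type (b), we insert into both ladders the same still smaller color, with the same middle continuation. Finally, we choose a third ladder with this middle part, whose other slopes occur in neither of the two. It has a common refinement of type (a) with each of them.
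\end{proof}

\subsection{Bracket and cobracket}\label{ssec:cubic}
The telescope $\Tel=\bigoplus_{i\ge1}(\sv FC(c_i)\oplus\se FC(c_i))$ computes $SH_*(W)$. The subcomplex $C^0\subset C$ of terms without $u^{-1}$ is $\Tel/\se FC(c_1)$, and it computes $SH^+_*(W)$. The \emph{erase map} $\sE$ is induced by the inclusion $C^0\subset C$.

The connecting map of the Gysin sequence sends $x\in\Tel[u^{-1}]$ to the coefficient of $u$ in $Dx$. By~\eqref{eq:elementary} it vanishes on $\se FC^{S^1}(c_1)$. So it descends to a chain map $\sM:C\to\Tel$, the \emph{mark map}.

The product $\mu$ is the pair of pants product, followed by the projection to $SH^+_*$. The coproduct $\lambda:SH_*\to SH^+_*\otimes SH^+_*$ counts pairs of pants over an interval, at whose endpoints the first, respectively second, output factors through a small Morse function~\cite[\S4.2]{LO}. With this target it is defined for every Liouville domain.

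\begin{proposition}\label{prop:cubic}
The cubic genus zero operations on $C$ induce $\sE\mu(\sM\otimes\sM)$ and $\frac12(\sE\otimes\sE)\lambda\sM$, up to the signs of the degree shift.
\end{proposition}

\begin{proof}
The proof of Proposition~\ref{prop:homology} applies to the subcomplex of $\fg_{0,3}$ without negative powers of $u$, with $M^\fr_{0,3}$ in place of $M_{0,3}$. So we can take $\cS_{0,3}=s/3!$, where $s$ is a symmetric cycle in this subcomplex which represents the generator. For $y$ without $u^{-1}$ we have $\omega(y,x)=\pm\langle y,\sM x\rangle$. Hence the two operations are $\sE\mu'(\sM\otimes\sM)$ and $\frac12(\sE\otimes\sE)\lambda'\sM$, where
$$
\mu':\Tel\otimes\Tel\to C^0,\qquad\lambda':\Tel\to C^0\otimes C^0
$$
are obtained by contracting $\Phi(s)$.

Every class of $\Tel$ is represented by $\se x$, with $x$ a cycle in $FC(c_i)$ and $i$ large. Pairing with $\se x$ restricts the corresponding coordinate of $s$ to the vertex $-b_i$.

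For $\mu'$ we restrict $s$ to a line running from $A$ to $B$. The result is a sum of $0$-chains of pairs of pants with total coefficient $1$. So $\mu'$ induces $\mu$.

For $\lambda'$ we restrict $s$ to the quadrant $\{-b_i\}\times[b_1,\infty)^2$, whose corner lies in $A$. We then apply the map~\eqref{eq:cone}, at the level of cells and with $j$ large, to both outputs. We obtain two $0$-chains of total coefficient $1$, with output colors $(c_1,c_{j+1})$ and $(c_{j+1},c_1)$, and a $1$-chain with output colors $(c_{j+1},c_{j+1})$ which connects their continuations. The family defining $\lambda$ is a triple of the same kind. Continuation is a quasi-isomorphism between the three complexes of cells involved, so any two such triples are homologous. Thus $\lambda'$ induces $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:independence} gives a canonical equivalence class of $N$-structures for each $N$. These classes are compatible, because one ladder of small mesh serves for both $N$ and $N+1$. Lemma~\ref{lem:limit} gives $\HH_W$. The operations on given homology classes are determined at finite $N$, so Proposition~\ref{prop:cubic} identifies them.

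Suppose the canonical bundle is trivialized. Grade $\Phi(Y)$ by the formal degree plus $\CZ+n-2$. This induces the stated grading of $V_W$, and $\Phi(\omega)$ pairs degrees with sum $2n-6=|\hbar|$. By~\eqref{eq:index}, the element $\Phi(\cS_{g,k})$ has degree
$$
6g-7+2k+n(2-2g-k)+(n-2)k=-1-(g-1)|\hbar| .
$$
All subsequent choices can be made homogeneous.
\end{proof}

\section{Transfer morphisms}\label{sec:transfer}

\begin{theorem}\label{thm:transfer}
Let $U\hookrightarrow\operatorname{int}W$ be an exact codimension zero embedding of Liouville domains with nondegenerate boundaries. There is a filtered morphism from $\HH_W$ to $\HH_U$ which induces the transfer map~\cite{Viterbo,Gutt} on filtered $SH^{S^1,+}_*$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:limit} it suffices to construct an $N$-morphism for each $N$. After changing $\theta$ by an exact compactly supported form, we may assume that it restricts to the Liouville form of $U$. The Liouville flow then embeds $\wh U$ into $\wh W$. Let $\varrho$ be the radial coordinate of $\wh U$. Fix $N$, a mesh $\eps$ which is small enough for both domains, and slopes $b_2<b_3<\cdots$ of this mesh which avoid the periods of both boundaries, with $b_2\le\eps$.

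\smallskip
{\it Step~1. The step function.} For large $L$, let $h\ge0$ be the usual smoothing of the function which equals $0$ on $U$, equals $\varrho-1$ for $1\le\varrho\le L$, is constant between $\{\varrho=L\}$ and $\{r=L\}$, and equals $r-1$ for $r\ge L$.

For a positive slope $b$, the orbits of $bh$ are of two kinds. The \emph{inner} ones lie in $\{\varrho<3/2\}$ and have actions in $[0,b]$. The \emph{outer} ones have actions $-(b-T)L+O(b)$, where $T<b$ is zero or a period of $\p U$ or $\p W$. Choose $L$ so that the outer actions are less than $-(N+3)$ for the finitely many slopes $b_i\le N+3$ with $i\ge2$.

Let $h_U$ agree with $h$ on $\{\varrho\le3\}$ and be linear on the rest of $\wh U$. Fix autonomous almost complex structures on $\wh W$ and $\wh U$ which agree on $\{\varrho\le3\}$. We take the first of contact type at infinity, and the second of contact type on $\{\varrho\ge5/4\}$. Then choose $b_1$ so small that $b_1h$ and $b_1h_U$ are very small in the sense of~\S\ref{ssec:small}. The outer orbits of $b_1h$ are constant and have negative action.

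\smallskip
{\it Step~2. One solution for both domains.} Let $\phi$ be a cutoff which equals $1$ on $\{\varrho\le2\}$ and is positive exactly on $\{\varrho<3\}$. Consider surfaces with a form $\alpha$ as before and a $1$-form $G$ with values in compactly supported functions on $\wh W$. We require $G$ to vanish to infinite order along $\{\varrho=3/2\}$. Each such surface gives Floer data
$$
K^W_m=h\alpha+\tfrac1mG,\qquad K^U_m=h_U\alpha+\tfrac1m\phi G,\qquad m=1,2,\dots
$$
Call a color or a cell in this class regular if it is regular for all these data at once. Generic colors are regular~\cite{FHS}. For small autonomous ones, this follows from the genericity of the Morse--Smale condition and Lemma~\ref{lem:small}.

The pairs $(\alpha,G)$ on a given surface form a convex set. By Remark~\ref{rem:classes}, \S\S\ref{sec:moduli}--\ref{sec:master} apply to this class. Choose in it a grounded ladder with slopes $b_i$, and a solution $\cS$. For each $m$ we obtain grounded ladders and solutions for $W$ and for $U$, and so structures on two models $C_W$ and $C_U$.

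Only finitely many cells enter the operations of complexity at most $N$ on inputs of total level at most $N+1$. Here we use that, by~\eqref{eq:index} and compactness, the high coefficients of each $\delta$ and $\kappa$ have zero count. More precisely, we only need the coefficients up to an order fixed before $m$ is chosen. Indeed, for each $m$ the complexes $C_{\le j}$ are filtered by the order in $u^{-1}$. The homology of each $\Phi(Y_j)$ in our range of levels is represented in order zero, and a boundary of order at most $a$ has a primitive of order at most $a+1$, because the circle acts on each Reeb orbit with finite stabilizer. So the maps in Lemmas~\ref{lem:split} and~\ref{lem:round} can be chosen to raise this order by amounts depending only on $N$ and the slopes.

On these finitely many cells the curvature of $K^W_m$ is $h\,d\alpha+O(1/m)$, with the error supported on the vertex surfaces. Since $h\,d\alpha\le0$, every solution satisfies
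\begin{equation}\label{eq:action}
\text{total output action}\le\text{total input action}+O(1/m).
\end{equation}
As $m\to\infty$, the orbits and their actions approach those of Step~1, so they are again inner or outer. The inner ones are exactly the orbits in $\wh U$.

\smallskip
{\it Step~3. Confinement.} We claim that, for large $m$, every solution over these cells whose legs have inner asymptotes stays in $\{\varrho<2\}$. This holds both in $\wh W$ and in $\wh U$, and the solution may be broken.

Apply Stokes' theorem to the part of the solution outside $\{\varrho<3/2\}$, with $h+1$ in place of $h$, as in~\cite[Lemma~7.2]{AS}. The boundary term is nonpositive because the data are standard along the hypersurface. The contributions of the two sides of a broken edge cancel. Hence this part has energy $O(1/m)$.

If the claim fails for arbitrarily large $m$, then by connectedness there are points mapped to $\{\varrho=2\}$. Energies and gradients are uniformly bounded. So near these points a subsequence converges to a solution for $h\alpha$ on a connected surface with cylindrical ends, which may be a cylinder. Outside $\{\varrho\le3/2\}$ the limit satisfies $du=X_h\otimes\alpha$. Thus the preimage of $\{\varrho=2\}$ is nonempty, open and closed. A circle in an end now gives a Reeb orbit of $\p U$ whose period is the absolute value of a slope. This contradiction proves the claim.

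Consequently the counts with inner asymptotes are the same for $W$ and for $U$.

\smallskip
{\it Step~4. The morphism.} Let $\pi:C_W\to C_U$ kill the outer orbits and keep the inner ones. By~\eqref{eq:action}, the cylinders in $D$ map outer orbits to outer orbits. Together with Step~3, this shows that $\pi$ commutes with $D_-$ and $D_+$ in the range under consideration.

An input $x$ enters an operation of positive complexity only through $D_+x$. By~\eqref{eq:elementary}, $D_+x$ only involves colors $c_i$ with $i\ge2$. The inner inputs have total action at most $N+2$. So if one of the inputs is outer, the total input action is less than $-1+o(1)$, and by~\eqref{eq:action} some output is outer. If all inputs and outputs are inner, Step~3 applies. Therefore $\pi$ intertwines all the operations which are needed to apply Lemma~\ref{lem:round}, and that lemma gives the required $N$-morphism. Dividing out the outer orbits of a step Hamiltonian is the definition of the transfer map.
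\end{proof}

\begin{corollary}\label{cor:invariance}
For every Liouville domain $W$, the space $SH^{S^1,+}_*(W)$ carries an $\IBL$ structure with zero linear part, whose isomorphism class is invariant under Liouville isomorphisms of $\wh W$. In particular, $\sE\mu(\sM\otimes\sM)$ and $(\sE\otimes\sE)\lambda\sM$ form an involutive Lie bialgebra.
\end{corollary}

\begin{proof}
Perturb $\p W$ in $\wh W$ to make it nondegenerate, and apply Lemma~\ref{lem:split} to a splitting $V_W=H(V_W)\oplus Z$. Rescaling the Liouville form only rescales the actions. So, given two nondegenerate domains with isomorphic completions, we may assume that one lies inside the other and that their difference is a piece of the symplectization. The transfer map is then an isomorphism on $SH^{S^1,+}_*$~\cite{Gutt}. Theorem~\ref{thm:transfer} gives a morphism between the two structures on homology whose linear part is invertible, so it is an isomorphism.
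\end{proof}

\section{Application to string topology}\label{sec:string}

Let $Q$ be a closed oriented manifold and $\Lambda Q$ its free loop space. All of the above holds when the orientations are twisted by a class in $H^2(W;\Z/2)$. The twist only multiplies the sign of a solution by the value of the class on its capped-off surface. We use the equivariant form of Viterbo's theorem~\cite{Viterbo,Abouzaid,Zhao}: with the twist by $w_2(Q)$,
$$
SH^{S^1,+}_*(D^*Q)\cong H^{S^1}_*(\Lambda Q,Q).
$$

\begin{theorem}\label{thm:string}
The space $H^{S^1}_*(\Lambda Q,Q)$ carries an $\IBL$ structure whose isomorphism class depends only on $Q$. For each bumpy metric, it is quasi-isomorphic to a structure on the good oriented closed geodesics which is filtered by length. If $Q$ is spin and is embedded as an exact Lagrangian in the interior of a Liouville domain $W$, then the transfer map extends to an $\IBL$ morphism
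$$
SH^{S^1,+}_*(W)\longrightarrow H^{S^1}_*(\Lambda Q,Q).
$$
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main} and Corollary~\ref{cor:invariance} to $D^*Q$, whose Reeb orbits are the oriented closed geodesics. For the last statement the twist is trivial, and we apply Theorem~\ref{thm:transfer} to a Weinstein neighborhood of $Q$.
\end{proof}

\begin{remark}
The last statement is a Floer theoretic form of the morphism proposed by Cieliebak and Latschev~\cite{CL}. No assumption on the dimension or on $\pi_1(Q)$ is made. For simply connected $Q$, it would be interesting to compare our higher operations with the ones studied by Cieliebak and Volkov~\cite{CV}.
\end{remark}

\end{document}
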